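# Rigid Čech–Stone remainders in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coskey and Farah conjectured that, under the Continuum Hypothesis, the corona of every separable nonunital C\*-algebra has a nontrivial automorphism. Farah and Shelah made the corresponding conjecture for Čech–Stone remainders. We disprove both. In ZFC, every autohomeomorphism of the remainder of the Lelek fan minus its vertex is trivial. Moreover, every countable group, including the one-element group, is the full homeomorphism group of the remainder of a connected locally compact Polish space of any prescribed positive dimension.

## 1. Introduction

For a locally compact Polish space $X$ write $X^*=\beta X\setminus X$. A homeomorphism $h:X^*\to Y^*$ is *trivial* if there are compact sets $K\subseteq X$, $K'\subseteq Y$ and a homeomorphism $\psi:X\setminus K\to Y\setminus K'$ such that $\psi\cup h$ is continuous. An automorphism of the corona $M(A)/A$ of a separable C\*-algebra is *trivial* if its graph, lifted to $M(A)^2$, is Borel in the strict topology.

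**Conjecture 1** (Coskey–Farah [4, Conjecture 1.2]). CH implies that the corona of every separable nonunital C\*-algebra has nontrivial automorphisms.

**Conjecture 2** (Farah–Shelah [8, Conjecture 6.2]). CH implies that $X^*$ has $2^{\aleph_1}$ nontrivial autohomeomorphisms for every noncompact locally compact Polish space $X$.

### Previous results

Under CH, nontrivial autohomeomorphisms of $X^*$ are known to exist in the following cases:

- $X$ is zero-dimensional (Rudin [15], Parovičenko [13]);
- $X$ is the half-line (Yu; see [10, §9]);
- $X$ is a topological sum of compact spaces [4, 8];
- $X$ is exhausted by compact sets whose boundaries have bounded finite size [8];
- $X$ is a manifold or, more generally, a "flexible" space (Vignati [16]).

Conjecture 1 holds for the compact operators (Phillips–Weaver [14]) and for all simple or stable algebras [4].

In the other direction, Vignati [17] proved that $\mathrm{OCA}+\mathrm{MA}_{\aleph_1}$ makes all these homeomorphisms and automorphisms trivial. Those axioms contradict CH, and [17] lists the general case of both CH conjectures as unknown. See [7] and [6] for surveys. To my knowledge, no noncompact locally compact Polish space was known whose remainder has only trivial autohomeomorphisms under CH.

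### New results

Everything below is proved in ZFC.

Let $C$ be a zero-dimensional compact metrizable space. Let $\varphi:C\to[0,\infty]$ be lower semicontinuous and not identically $\infty$. The closed set
$$X=\{(c,t)\in C\times[0,\infty):t\ge\varphi(c)\}$$
is a union of vertical rays. We call $X$ a *Lelek brush* if the *endpoints* $(c,\varphi(c))$ of these rays are dense in $X$.

For an example, let $\mathbb N=\{1,2,\dots\}$, put $w(A)=\sum_{k\in A}1/k$ for $A\subseteq\mathbb N$, and set
$$L=\{(A,t)\in 2^{\mathbb N}\times[0,\infty):t\ge w(A)\}.$$
If $(A,t)\in L$, then any truncation $A\cap[1,m]$ can be extended, using integers above $m$, to a set $B$ with $w(B)=t$. So $L$ is a Lelek brush. It is one-dimensional and embeds as a closed subset of the plane.

**Theorem A.** *Every homeomorphism between the remainders of two Lelek brushes is trivial. In particular, $L^*$ has only trivial autohomeomorphisms.*

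The space $L$ is the Lelek fan minus its vertex [2, 3]. It is also homeomorphic to the Julia set of $\lambda e^z$ for $0<\lambda<1/e$ [1]. We do not use these identifications.

**Theorem B.** *Let $G$ be a countable group and $Z$ a nonempty locally compact Polish space. There is a connected, noncompact, locally compact Polish space $Y$ such that:*

1. *$Y$ contains a closed copy of $Z$, and $\dim Y=\max(1,\dim Z)$;*
2. *$Y^*$ is connected;*
3. *an action of $G$ on $Y$ induces an isomorphism $G\cong\operatorname{Homeo}(Y^*)$.*

*There are $2^{\aleph_0}$ such spaces with pairwise nonhomeomorphic remainders.*

**Corollary.** *The conclusions of Conjectures 1 and 2 are refutable in ZFC. There is a separable, nonunital, commutative C\*-algebra whose corona has no automorphism except the identity.*

Indeed, take $G=\{1\}$; the corona of $C_0(Y)$ is $C(Y^*)$. So no change in the definition of "trivial" can rescue either conjecture. By the zero-dimensional case above, dimension one is the least possible.

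### The method

The method has a parallel in Koushesh's study [12] of one-point metrizable extensions, which builds on [11]. He works with sums of noncompact pieces, each of which leaves its own nonempty clopen set in the remainder. He recovers a compact space from such clopen sets by Stone duality, and then shows that its point at infinity is preserved [12, §4]. He also describes the extensions of a space by the zero-sets of its Čech–Stone compactification that miss it [12, Theorem 2.2].

We work with rays as the pieces. Stone duality recovers $\beta E$, where $E$ is the space of rays, and zero-sets missing $E$ distinguish the points at infinity. A homeomorphism of $X^*$ therefore permutes the individual rays. We then show that it moves limits of endpoints according to that permutation. These limits are dense in $X^*$.

## 2. General lemmas

In this section $X$ and $X'$ are noncompact locally compact Polish spaces, and $I=[0,1]$. A bar over a set denotes closure in the Čech–Stone compactification, and $F^*=\overline F\setminus X$. We use the following standard facts; see [5] for background.

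**(F1)** If $F,F'$ are closed in a normal space, then $\overline F=\beta F$ and $\overline{F\cap F'}=\overline F\cap\overline{F'}$. A point of $\overline F\setminus\overline{F'}$ lies in the closure of a closed subset of $F$ disjoint from $F'$.

**(F2)** A proper map $f:X\to X'$ is closed, and $\beta f(F^*)=f(F)^*$ for closed $F$.

**(F3)** If $A$ is dense in $X$, every nonempty open subset of $X^*$ contains $B^*$ for some infinite $B\subseteq A$ that is closed and discrete in $X$.

**(F4)** In a nondegenerate continuum, each neighbourhood of a point contains a nondegenerate subcontinuum through that point.

A finite family of sets is *irredundant* if no member is contained in the union of the others. For $m\in\{2,3\}$, a point $p$ of a compact space is *$m$-branching* if every neighbourhood of $p$ contains an irredundant family of $m$ continua through $p$. This is a local topological property.

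**Lemma 2.1.** *Let $S\subseteq X$ be closed and a topological sum of compact sets, and let $A\subseteq S$ be closed. If $S^*$ contains an irredundant family of $m$ continua through a point of $A^*$, then $S$ contains an irredundant family of $m$ continua through a point of $A$.*

*Proof.* Let $K_1,\dots,K_m$ be the continua and $p\in A^*$ their common point. Choose $y_i\in K_i\setminus\bigcup_{j\ne i}K_j$. In $\beta S$ choose closed neighbourhoods $W_i$ of $K_i$ and $V_i\subseteq W_i$ of $y_i$ with $V_i\cap W_j=\emptyset$ for $j\neq i$. Put $F_i=W_i\cap S$. Let $P_i$ be the union of the components of $F_i$ that meet $V_i$. Then $K_i\subseteq\overline{F_i}$ and $y_i\in\overline{P_i}$.

The space of components of a compact Hausdorff space is compact, Hausdorff and zero-dimensional. Apply this to each compact summand of $F_i$. It follows that $P_i$ is closed, and that every closed subset of $F_i$ disjoint from $P_i$ is separated from $P_i$ by a clopen subset of $F_i$. By (F1), each point of $\overline{F_i}\setminus\overline{P_i}$ is separated from $y_i$ by a clopen subset of $\overline{F_i}$. Hence $K_i\subseteq\overline{P_i}$.

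Thus $p\in\overline A\cap\bigcap_i\overline{P_i}$, and there is a point $x\in A\cap\bigcap_iP_i$. The component of $x$ in $F_i$ is a continuum that meets $V_i$ and misses $V_j$ for $j\ne i$. These $m$ components form the required family. ∎

The next continua are variants of the standard subcontinua of $[0,\infty)^*$ (see [10]). Let $H\subseteq X$ be closed, and let $\sigma:H\times I\to X$ be a proper map with $\sigma(x,0)=x$. Write $\sigma_1=\sigma(\cdot,1)$. Let $\rho:\beta(H\times I)\to\beta H$ extend the projection. For $p\in H^*$ put
$$K_\sigma(p)=\beta\sigma(\rho^{-1}(p))\subseteq X^*.$$

**Lemma 2.2.**

1. *$K_\sigma(p)$ is a continuum containing $p$ and $\beta\sigma_1(p)$.*
2. *If $F\subseteq H$ is closed and $p\in F^*$, then $K_\sigma(p)\subseteq\sigma(F\times I)^*$.*
3. *The set $\{(p,y):y\in K_\sigma(p)\}$ is closed in $H^*\times X^*$.*

*Proof.* (1) Let $j_s:\beta H\to\beta(H\times I)$ extend $x\mapsto(x,s)$. Then $\rho j_s$ is the identity, so $K_\sigma(p)$ contains the two stated points.

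Suppose $\rho^{-1}(p)$ is disconnected. Choose a continuous $f:\beta(H\times I)\to I$ with $f(\rho^{-1}(p))=\{0,1\}$ and $f(j_0p)=0$. The set
$$O=\{x\in\beta H:f(j_0x)<1/2\}\setminus\rho(f^{-1}(1/2))$$
is an open neighbourhood of $p$. Since $I$ is connected, $f<1/2$ on $(O\cap H)\times I$. This set is dense in $\rho^{-1}(O)$, so $f\le1/2$ on $\rho^{-1}(p)$, a contradiction.

(2) Suppose a point of $\rho^{-1}(p)$ lies outside $\overline{F\times I}$. It then lies in the closure of a closed set $W\subseteq H\times I$ disjoint from $F\times I$. The projection of $W$ is closed, misses $F$, and has $p$ in its closure. This contradicts (F1).

(3) This set is the image of the compact set $\rho^{-1}(H^*)$ under $(\rho,\beta\sigma)$. ∎

**Lemma 2.3.** *Let $h:X^*\to X'^*$ be a homeomorphism, and let $\gamma:A\to A'$ be a bijection between dense subsets of $X$ and $X'$. Suppose that a sequence $(x_k)$ in $A$ tends to infinity if and only if $(\gamma x_k)$ does, and that in this case*
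$$h(\lim\nolimits_{\mathcal U}x_k)=\lim\nolimits_{\mathcal U}\gamma x_k$$
*for every free ultrafilter $\mathcal U$. Then $h$ is trivial.*

*Proof.* Let $R$ be the closure of the graph of $\gamma$ in $X\times X'$. Both $\gamma$ and $\gamma^{-1}$ preserve relative compactness. So the two projections of $R$ are proper. They have dense images and are therefore onto.

Let $f\in C(\beta X')$, and let $\tilde f\in C(\beta X)$ extend $f\circ h$. The hypothesis gives $\tilde f(x)-f(\gamma x)\to0$ as $x\in A$ tends to infinity. By continuity,
$$\tilde f(x)-f(y)\to0\quad\text{as }(x,y)\to\infty\text{ in }R.\tag{1}$$
Consequently $h(\lim_{\mathcal U}x_k)=\lim_{\mathcal U}y_k$ whenever $(x_k,y_k)\to\infty$ in $R$.

We claim that the points of $X$ with more than one $R$-partner lie in a compact set $B$. Otherwise there are $x_k\to\infty$ with partners $y_k\ne y_k'$. Both partner sequences tend to infinity. After passing to a subsequence, their ranges are disjoint closed sets. Their $\mathcal U$-limits then differ, although both equal $h(\lim_{\mathcal U}x_k)$. This proves the claim. Since $h$ is injective, the same argument gives a compact $B'\subseteq X'$ containing all points with more than one partner.

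Let $R_0=\{(x,y)\in R:x\in B\text{ or }y\in B'\}$, and let $K,K'$ be the projections of this compact set. A point of $R\setminus R_0$ shares neither coordinate with another point of $R$. Since the projections are closed maps, they take $R\setminus R_0$ homeomorphically onto $X\setminus K$ and $X'\setminus K'$. Thus $R\setminus R_0$ is the graph of a homeomorphism $\psi$. By (1), $f\circ(\psi\cup h)$ is continuous for every $f\in C(\beta X')$. So $\psi\cup h$ is continuous. ∎

## 3. Recovering the rays

Let $X$ be a Lelek brush. Call $t$ the *height* of $(c,t)$, and write $(c,t)+s=(c,t+s)$. Closed subsets of $X$ of bounded height are compact. Put
$$E=\{c:\varphi(c)<\infty\},\qquad E_n=\{c:\varphi(c)\le n\}.$$
For $c\in E$, let $R_c=\{c\}\times[\varphi(c),\infty)$ and $e(c)=(c,\varphi(c))$.

Each $E_n$ is a compact subset of $C$. We give $E$ the **direct limit topology**: a set is closed if and only if its intersection with every $E_n$ is compact in $C$. Each $E_n$ keeps its topology. The projection $\pi:X\to E$ is continuous, since it maps the points of height at most $n$ into $E_n$. A set $D\subseteq E$ is closed and discrete if and only if every $D\cap E_n$ is finite.

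Disjoint closed sets $A,B\subseteq E$ are separated by a clopen set. Indeed, choose inductively relatively clopen sets $U_n\subseteq E_n$ with
$$A\cap E_n\subseteq U_n\subseteq E_n\setminus B,\qquad U_{n+1}\cap E_n=U_n.$$
Each step separates two disjoint compact subsets of a zero-dimensional compact space. Then take $\bigcup_nU_n$. Thus $E$ is normal and $\beta E$ is zero-dimensional.

Let $\hat\pi:X^*\to\beta E$ be the restriction of $\beta\pi$. Note that $\hat\pi(R_c^*)=\{c\}$.

**Lemma 3.1.** *Taking preimages under $\hat\pi$ is an isomorphism from the clopen algebra of $\beta E$ onto that of $X^*$.*

*Proof.* The map is injective because the range of $\hat\pi$ contains $E$.

Let $V\subseteq X^*$ be clopen, and extend its characteristic function to a continuous $f:\beta X\to I$. The set $f^{-1}(1/2)$ is a compact subset of $X$, so it lies strictly below some height $n_0$. On the part of any ray at height at least $n_0$, the function $f-1/2$ has constant sign. Let $U$ be the set of $c\in E$ for which this sign is positive. For $n\ge n_0$, the set
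$$U\cap E_n=\{c\in E_n:f(c,n)>1/2\}$$
is clopen in $E_n$. Hence $U$ is clopen in $E$. The sets $\pi^{-1}(U)$ and $\{f>1/2\}$ agree above height $n_0$, so $V=\hat\pi^{-1}(\overline U)$. ∎

**Lemma 3.2.** *A point of $\beta E$ belongs to $E$ if and only if it is the limit of a sequence of distinct points of $\beta E$.*

*Proof.* Given $c\in E$, choose endpoints $e(c_k)\to e(c)+1$. Eventually the $c_k$ differ from $c$ and lie in a single $E_n$. They converge to $c$ there, and a subsequence consists of distinct points.

The converse is classical; we include the argument. Let $p\in\beta E\setminus E$. Since $E$ is $\sigma$-compact, $p$ lies in a zero-set missing $E$. That is, there is a continuous $f:\beta E\to I$ with $f(p)=0$ and $f>0$ on $E$.

Suppose that distinct points $p_k\ne p$ converge to $p$. Choose pairwise disjoint open sets $O_k\ni p_k$ on which $f<f(p_k)+1/k$. The family $(O_k\cap E)$ is locally finite in $E$. Choose continuous $u_k:\beta E\to I$ vanishing outside $O_k$ with $u_k(p_k)=1$. Then $\sum_{k\text{ even}}u_k$ is bounded and continuous on $E$. Its extension to $\beta E$ equals $u_k$ on $O_k$ for even $k$, and vanishes on $O_k$ for odd $k$. Its values at the $p_k$ therefore alternate between $0$ and $1$, a contradiction. ∎

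We use primes for the objects associated with a second Lelek brush $X'$.

**Proposition 3.3.** *For every homeomorphism $h:X^*\to X'^*$ there is a unique homeomorphism $g:E\to E'$ with $\hat\pi'\circ h=\beta g\circ\hat\pi$.*

*Proof.* Lemma 3.1 and Stone duality give a unique homeomorphism $\beta E\to\beta E'$ satisfying the identity. By Lemma 3.2 it maps $E$ onto $E'$. ∎

## 4. Recovering the endpoints

**Lemma 4.1.** *Let $X$ be a Lelek brush.*

1. *No point of $X^*$ is $3$-branching.*
2. *If $A\subseteq X$ is a closed set of endpoints, no point of $A^*$ is $2$-branching in $X^*$.*
3. *Let $F\subseteq X$ be closed. Suppose that for each $n$ there is $\varepsilon_n>0$ with $t-\varphi(c)\ge\varepsilon_n$ whenever $(c,t)\in F$ and $t\le n$. Then every point of $F^*$ is $2$-branching in $X^*$.*

*Proof.* Consider the sets
$$\{(c,t)\in X:\operatorname{dist}(t,\mathbb Z)\le1/3\},\qquad\{(c,t)\in X:\operatorname{dist}(t,\mathbb Z)\ge1/6\}.$$
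Both are closed and are topological sums of compact sets. Extending $\operatorname{dist}(t,\mathbb Z)$ to $\beta X$ shows that every point of $X^*$ has a neighbourhood $S^*$, where $S$ is one of these two sets.

Every continuum in $X$ is an interval in a ray. Among three intervals with a common point, one lies in the union of the other two. Two intervals containing the endpoint of a ray are nested. So Lemma 2.1 gives (1) and (2).

For (3), let $N$ be a neighbourhood in $X^*$ of $p\in F^*$. Choose an open $O\subseteq\beta X$ with $p\in O$ and $\overline O\cap X^*\subseteq N$. Shrinking $F$ while keeping $p\in F^*$, we may assume that $F\subseteq O$ and $F=\bigcup_nF_n$. Here $n$ ranges over integers of one parity, and $F_n$ is compact with heights in $[n,n+1]$. By the hypothesis and compactness, there are $\delta_n\in(0,1/10)$ with
$$F_n+[-2\delta_n,2\delta_n]\subseteq O\cap X.$$
For some $r\in\{0,\dots,5\}$ we have $p\in H^*$, where
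$$H=\bigcup_n\{(c,t)\in F_n:t/\delta_n\in[r,r+1]+6\mathbb Z\}.$$
Define proper maps $\sigma^\pm:H\times I\to X$ by $\sigma^\pm(x,s)=x\pm2s\delta_n$ for $x\in H\cap F_n$. Images belonging to different $n$ are disjoint. For fixed $n$, the quantity $t/\delta_n-r$ lies, modulo $6$,

- in $[0,3]$ on the image of $\sigma^+$, and in $[2,3]$ on the image of $\sigma_1^+$;
- in $[-2,1]$ on the image of $\sigma^-$, and in $[-2,-1]$ on the image of $\sigma_1^-$.

Hence the closed sets $\sigma_1^\pm(H)$ and $\sigma^\mp(H\times I)$ are disjoint. By Lemma 2.2, the continua $K_{\sigma^+}(p)$ and $K_{\sigma^-}(p)$ contain $p$ and lie in $N$. Moreover $\beta\sigma_1^\pm(p)\in K_{\sigma^\pm}(p)\setminus K_{\sigma^\mp}(p)$. ∎

**Lemma 4.2.** *Let $D\subseteq E$ be closed and discrete. If $p\in X^*$ is not $2$-branching and $\hat\pi(p)\in\overline D$, then $p\in e(D)^*$.*

*Proof.* By Lemma 4.1(3), $p\notin(X+1)^*$. So $p\in F^*$ for a closed set $F$ on which $t<\varphi(c)+1$.

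Suppose $p\notin(\pi^{-1}D)^*$. Then we can also take $F$ disjoint from $\pi^{-1}D$. The points of $F$ over $E_n$ have height at most $n+1$, so $\pi(F)\cap E_n$ is compact for every $n$. Thus $\pi(F)$ is closed in $E$ and disjoint from $D$. But $\hat\pi(p)\in\overline{\pi(F)}\cap\overline D$, contradicting (F1). Therefore $p\in(\pi^{-1}D)^*$.

Only finitely many rays over $D$ start below any given height. In particular, $e(D)$ is closed and discrete. If $p\notin e(D)^*$, then $p$ lies in the closure of a closed subset of $\pi^{-1}D$ that misses $e(D)$. By the same finiteness and compactness, that subset satisfies the hypothesis of Lemma 4.1(3). Then $p$ is $2$-branching, a contradiction. ∎

The following statement contains Theorem A.

**Theorem 4.3.** *Let $h$ and $g$ be as in Proposition 3.3. Then $h$ is trivial, $h$ is determined by $g$, and $h(R_c^*)=(R'_{g(c)})^*$ for all $c\in E$.*

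*Proof.* Define a bijection between the endpoint sets by $\gamma(e(c))=e'(g(c))$. We have $e(c_k)\to\infty$ if and only if $k\mapsto c_k$ is finite-to-one with closed discrete range in $E$. Both $g$ and $g^{-1}$ preserve this condition.

Take such a sequence, with range $D$, and let $p=\lim_{\mathcal U}e(c_k)$. By Lemma 4.1(2), $p$ is not $2$-branching. Hence neither is $h(p)$. Also
$$\hat\pi'(h(p))=\lim\nolimits_{\mathcal U}g(c_k)\in\overline{g(D)}.$$
Lemma 4.2 gives $h(p)\in e'(g(D))^*$. Now $\pi'$ maps the closed discrete set $e'(g(D))$ bijectively onto the closed discrete set $g(D)$. By (F1), $\hat\pi'$ is injective on $e'(g(D))^*$. Therefore
$$h(\lim\nolimits_{\mathcal U}e(c_k))=\lim\nolimits_{\mathcal U}e'(g(c_k)).$$
By Lemma 2.3, $h$ is trivial. By (F3), these limits are dense in $X^*$, so $g$ determines $h$.

Finally, a homeomorphism $\psi$ inducing $h$ maps a tail of $R_c$ into a single ray $R'_d$. Hence $h(R_c^*)\subseteq(R'_d)^*$, and applying $\hat\pi'$ gives $d=g(c)$. The same argument for $h^{-1}$ gives equality. ∎

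## 5. Gluing rays

A *gluing* of a Lelek brush $X$ is a proper surjection $q:X\to Y$ onto a locally compact Polish space, together with a closed set $T\subseteq X$, such that:

- **(G1)** every $(c,t)\in T$ has $t\in3\mathbb Z$ and $t\ge\varphi(c)+2$;
- **(G2)** $q^{-1}(q(x))=\{x\}$ for $x\notin T$;
- **(G3)** $T$ is the union of disjoint closed sets $T_0,T_1$ with $q(T_0)=q(T_1)$.

Write $\hat q:X^*\to Y^*$ for the induced surjection.

**Proposition 5.1.** *Let $q:X\to Y$ and $q':X'\to Y'$ be gluings. For every homeomorphism $h:Y^*\to Y'^*$ there is a unique homeomorphism $\tilde h:X^*\to X'^*$ with $\hat q'\circ\tilde h=h\circ\hat q$.*

*Proof.* **Step 1: the glued set.** Let $\Sigma=\hat q(T^*)$. If $p\in X^*\setminus T^*$ and $y\in X^*\setminus\{p\}$, choose disjoint closed sets $F,F'$ with $p\in F^*$, $y\in F'^*$ and $F\cap T=\emptyset$. By (G2), the closed sets $q(F)$ and $q(F')$ are disjoint. So $\hat q(p)\ne\hat q(y)$. Thus $\hat q^{-1}(\Sigma)=T^*$, and $\hat q$ restricts to a homeomorphism $X^*\setminus T^*\to Y^*\setminus\Sigma$.

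By (G1), $T$ is a sum of zero-dimensional compact sets, so $T^*$ is totally disconnected. This has the following consequence.

> $(\dagger)$ The map $\hat q$ sends an irredundant family of nondegenerate continua to an irredundant family.

Indeed, the part of one member outside the others is nonempty and relatively open. By (F4) it contains a point outside $T^*$, and the $\hat q$-fibre of that point is a singleton.

We claim that $\Sigma$ is exactly the set of $3$-branching points of $Y^*$. Points outside $\Sigma$ are not $3$-branching, by Lemma 4.1(1). Let $N$ be a neighbourhood of $z\in\Sigma$. By (G3), $z$ has preimages $p_0\in T_0^*$ and $p_1\in T_1^*$. Choose disjoint neighbourhoods $N_0,N_1$ of these points inside $\hat q^{-1}(N)$. Lemma 4.1(3) gives an irredundant pair of continua through $p_0$ in $N_0$, and a nondegenerate continuum through $p_1$ in $N_1$. Applying $(\dagger)$ proves the claim.

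It follows that $h(\Sigma)=\Sigma'$. So $h$ induces a homeomorphism
$$h_0:X^*\setminus T^*\to X'^*\setminus T'^*.$$

**Step 2: upward continua.** Let $\sigma(x,s)=x+s$ on $X\times I$, and write $K(p)=K_\sigma(p)$. Let $J=T+[-1,1]$. This closed subset of $X$ contains no endpoints, so $X^*\setminus J^*$ is dense by (F3). We need three facts.

(a) *If $y\notin J^*$, then $K(y)\cap T^*=\emptyset$.* Choose a closed $F$ disjoint from $J$ with $y\in F^*$. Then $F+I$ misses $T$, and Lemma 2.2(2) applies.

(b) *If $p\in T^*$, then $K(p)\cap T^*=\{p\}$, so $\hat q$ is injective on $K(p)$.* Given another point $y\in T^*$, choose disjoint closed $F,F'\subseteq T$ with $p\in F^*$ and $y\in F'^*$. By (G1), $F+I$ misses $F'$. So $y\notin K(p)$.

(c) *If $p\in T^*$, any two subcontinua of $K(p)$ containing $p$ are nested.* The set $S=T+I$ is closed and a sum of compact sets, and $K(p)\subseteq S^*$. Each component of $S$ is a segment meeting $T$ only at its lower end. Apply Lemma 2.1 with $A=T$ and $m=2$.

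**Step 3: extending $h_0$.** Let $\Gamma\subseteq X^*\times X'^*$ be the closure of the graph of $h_0$. It projects onto both factors, and $\hat q'(y')=h\hat q(y)$ for all $(y,y')\in\Gamma$.

Suppose $(p,p_1),(p,p_2)\in\Gamma$ with $p_1\ne p_2$. Then $z=h\hat q(p)$ lies in $\Sigma'$, so $p\in T^*$. Put $M=h\hat q(K(p))$. By (b) and (c), the subcontinua of $M$ containing $z$ are nested.

Choose a net $y_\alpha\in X^*\setminus J^*$ with $(y_\alpha,h_0y_\alpha)\to(p,p_1)$. By (a), the sets
$$\{(y,h_0y):y\in K(y_\alpha)\}$$
are continua in $\Gamma$. A subnet converges in the Vietoris topology to a continuum $\Lambda\subseteq\Gamma$ containing $(p,p_1)$.

By Lemma 2.2, the first projection of $\Lambda$ lies in $K(p)$ and contains both $p$ and $\beta\sigma_1(p)$. These two points differ, because $T$ and $T+1$ are disjoint. Let $M_1$ be the second projection of $\Lambda$. By (b), $\hat q'(M_1)$ is a nondegenerate subcontinuum of $M$. So $M_1$ is a nondegenerate continuum through $p_1$.

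In the same way we obtain $M_2$ through $p_2$. By (F4), we may shrink $M_1$ and $M_2$ to disjoint nondegenerate continua through $p_1$ and $p_2$. By $(\dagger)$, their images under $\hat q'$ are subcontinua of $M$ through $z$ that are not nested. This is a contradiction.

Thus $\Gamma$ is the graph of a function and, by symmetry, of a bijection $\tilde h$. Since $\Gamma$ is compact, $\tilde h$ is a homeomorphism. It is unique because $X^*\setminus T^*$ is dense. ∎

## 6. Proof of Theorem B

We code $G$ by a graph, following the classical method of Frucht and de Groot (see [9]), and glue rays along its edges.

### The graph

Fix an infinite set $P\subseteq\mathbb N$ and a surjection $k\mapsto s_k$ from $P$ onto $G$. Let $\Delta_P$ have vertex set $G\times\omega$, where $\omega=\{0,1,\dots\}$, and the following edges:

- *path edges* from $(a,n)$ to $(a,n+1)$;
- *cross edges* from $(a,6k)$ to $(as_k,6k+3)$, for $k\in P$.

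This graph is connected. The cross edges are exactly the edges joining two vertices of degree $3$. So an isomorphism $\Delta_P\to\Delta_{P'}$ preserves path edges and has the form $(a,n)\mapsto(\theta(a),n)$. In particular, $P=P'$.

For an automorphism we also have $\theta(as_k)=\theta(a)s_k$ for all $k\in P$, so $\theta(a)=\theta(1)a$. Thus the automorphisms of $\Delta_P$ are exactly the left translations.

### The space

Let $X=G\times L$, with $G$ discrete. To regard $X$ as a Lelek brush, fix an injection $\nu:G\to\omega$. On $(\omega+1)\times2^{\mathbb N}$ put $\varphi(\nu(a),A)=3\nu(a)+w(A)$, and put $\varphi=\infty$ elsewhere. Identify $(a,A,t)$ with $((\nu(a),A),t+3\nu(a))$. We keep the coordinates $(a,A,t)$, since the shift does not affect (G1).

List the finite subsets of $\mathbb N$ without repetition as $A_0,A_1,\dots$. Identify the vertex $(a,n)$ with $(a,A_n)\in E$. Truncating subsets of $\mathbb N$ shows that the vertices are dense in $E$ and that the union of their rays is dense in $X$.

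Let $(m_j,r_j,n_j)$, $j\in\mathbb N$, list the triples
$$(n,1,n+1)\quad(n\in\omega),\qquad(6k,s_k,6k+3)\quad(k\in P),$$
each infinitely often. Choose positive multiples $t_1<t_2<\cdots$ of $3$ with
$$t_j\ge2+\max\{w(A_{m_j}),w(A_{n_j})\}.$$

Cover $Z$ by a locally finite family of nonempty compact sets $Z_j$, indexed by a subset of $\mathbb N$. The sets $A$ with $\{4^k:k\in\mathbb N\}\subseteq A\subseteq\{2^k:k\in\mathbb N\}$ form a Cantor set. They are all infinite and satisfy $w(A)\le1$. Inside this Cantor set choose pairwise disjoint Cantor sets $Q_{j,0},Q_{j,1}$, one pair for each $Z_j$. Choose continuous surjections $f_{j,i}:Q_{j,i}\to Z_j$.

Let $W=(G\times\mathbb N)\sqcup(G\times Z)$. Define sets $T_0,T_1\subseteq X$ and a map $f:T=T_0\cup T_1\to W$ as follows, where $a$ and $j$ take all possible values:
$$
\begin{array}{lll}
T_0:&(a,A_{m_j},t_j)\mapsto(a,j),&(a,A,t_j)\mapsto(a,f_{j,0}(A))\quad(A\in Q_{j,0});\\[2pt]
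T_1:&(ar_j,A_{n_j},t_j)\mapsto(a,j),&(a,A,t_j)\mapsto(a,f_{j,1}(A))\quad(A\in Q_{j,1}).
\end{array}
$$
The sets $T_0,T_1$ are disjoint and closed. The map $f$ is continuous and proper, and $f(T_0)=f(T_1)=W$.

Let $Y=Y_P$ be the adjunction space $X\cup_fW$. The natural surjection $q:X\to Y$ is closed and has compact fibres, because $f$ has these properties. Hence $Y$ is a noncompact locally compact Polish space, and $q$ is a gluing.

The space $W$ is closed in $Y$, and its complement is homeomorphic to the $\sigma$-compact one-dimensional space $X\setminus T$. So $Y$ contains a closed copy of $Z$. The countable closed sum theorem gives $\dim Y=\max(1,\dim Z)$.

Let $c,d\in E$ be distinct. If they are adjacent vertices, then $q(R_c)\cap q(R_d)$ contains an infinite subset of the closed discrete set $G\times\mathbb N$. Otherwise this intersection has at most one point: nonadjacent vertex rays are not glued to each other, and any other ray meets $T$ at most once. By (F1) and (F2),
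$$\hat q(R_c^*)\cap\hat q(R_d^*)\ne\emptyset\iff c\text{ and }d\text{ are adjacent vertices of }\Delta_P.\tag{2}$$

### Connectedness

The images of the vertex rays have a connected dense union, so $Y$ is connected.

By Lemma 3.1, a clopen subset of $Y^*$ pulls back to $\hat\pi^{-1}(\overline U)$ for some clopen $U\subseteq E$. By (2) and the connectedness of $\Delta_P$, the set $U$ contains all vertices or none. The vertices are dense, so $U=E$ or $U=\emptyset$. Hence $Y^*$ is connected.

### Homeomorphisms

Let $h:Y_P^*\to Y_{P'}^*$ be a homeomorphism. Let $\tilde h$ be its lift from Proposition 5.1, and let $g$ be the associated homeomorphism of ray spaces. By Theorem 4.3 and (2), $g$ restricts to an isomorphism $\Delta_P\to\Delta_{P'}$. Hence $P=P'$. This gives $2^{\aleph_0}$ pairwise nonhomeomorphic remainders.

The group $G$ acts on $X$ and $W$ by left translation, and $f$ is equivariant. So $G$ acts on $Y$ and on $Y^*$.

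If $h\in\operatorname{Homeo}(Y^*)$, then $g$ agrees on the vertices with translation by some $b\in G$. By density it does so on all of $E$. Since $g$ determines $\tilde h$, both $\tilde h$ and $h$ are induced by $b$.

Finally, suppose $b$ acts as the identity on $Y^*$. By uniqueness of lifts it acts as the identity on $X^*$, and therefore on $E$. So $b=1$. Thus $G\to\operatorname{Homeo}(Y^*)$ is an isomorphism. ∎
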